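\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\mix}{\mathrm{mix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Carleson's theorem for multilinear rough singular integrals]
{The polynomial Carleson theorem for multilinear rough singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
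Let $\Omega\in L^q(\Sp^{md-1})$, $q>1$, have mean zero. We prove that the
$m$-linear singular integral with kernel $\Omega(y/|y|)|y|^{-md}$ remains bounded
after taking the supremum over all truncations and all modulations by real
polynomials of bounded degree on $\R^{md}$. The range of exponents is that of the
unmodulated operator, and it is optimal. The proof rests on a smoothing estimate
that is uniform in the phase and the scale, and on a quantitative Carleson theorem
for kernels that are regular in one variable, which we apply to one input function
at a time.
\end{abstract}

\maketitle

\section{Introduction}

Operators of the form
$\sup_P|p.v.\int_{\R^d}e^{iP(y)}K(y)f(x-y)\,dy|$ originate in the work of
Carleson \cite{Car} and Hunt \cite{Hunt} on Fourier series, where $K(y)=1/y$ and
$P$ is linear. Sj\"olin \cite{Sj} treated smooth singular kernels in higher
dimensions. Polynomial phases were considered by Ricci and Stein \cite{RS} without
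the supremum, and by Stein and Wainger \cite{SW} with a supremum over polynomials
without linear terms. Lie \cite{Lie} developed the method of Fefferman \cite{Fef}
to bound the supremum over all polynomials of bounded degree on the line.
Zorin-Kranich \cite{ZK} extended this to H\"older continuous kernels on $\R^d$,
and Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST} to doubling
metric measure spaces. Becker \cite{Bec} and Becker and Durcik \cite{BD} obtained
versions with weaker dependence on the regularity of the kernel. For homogeneous
kernels without angular regularity, we refer to \cite{LZ,CJ} for a fixed
polynomial and to \cite{DL} for the Stein--Wainger supremum.

This paper concerns the multilinear problem. Let $m\ge2$, $d\ge1$ and $n=md$, and
write $y=(y_1,\dots,y_m)\in(\R^d)^m$ and $\vec f=(f_1,\dots,f_m)$. For
$\Omega\in L^1(\Sp^{n-1})$ with mean zero, the multilinear rough singular integral
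is
\[
T_\Omega(\vec f)(x)=p.v.\int_{\R^n}\frac{\Omega(y/|y|)}{|y|^n}
\prod_{j=1}^mf_j(x-y_j)\,dy .
\]
For smooth $\Omega$ it is covered by the theory of Coifman and Meyer \cite{CM},
Kenig and Stein \cite{KS}, and Grafakos and Torres \cite{GT}. Grafakos, He and
Honz\'ik \cite{GHH} proved the bilinear estimates for bounded $\Omega$. After
further progress in \cite{GHS,HP,GHHP}, Dosidis and Slav\'ikov\'a \cite{DS} showed
that $T_\Omega$ maps $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$ for every
$\Omega\in L^q$, $q>1$, exactly when the exponents, taken with $1<p_j<\infty$ and
$\frac1p=\sum_j\frac1{p_j}$, belong to
\[
\mathcal H^q=\Big\{(p_1,\dots,p_m,p):\ \sum_{j\in J}\frac1{p_j}<\frac{|J|}{q'}+\frac1q
\ \text{ for all nonempty }J\subset\{1,\dots,m\}\Big\}.
\]
Park \cite{Park} obtained the same range for the maximal truncations. See
\cite{BS} for another proof when $m=2$, and \cite{Cen} for recent endpoint results.

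Maximal modulations entered the multilinear theory with the theorem of Li and
Muscalu \cite{LM}, which treats linear phases and smooth Coifman--Meyer
multipliers. This leaves the question whether the multilinear Carleson theorem
holds for rough kernels, and for polynomial phases. We are not aware of an earlier
result for rough multilinear kernels, even with linear phases and bounded
$\Omega$. We answer the question affirmatively, in all dimensions and in the whole
range $\mathcal H^q$.

\section{Main results and methodology}

Fix $D\ge1$ and let $\cP_N$ be the space of real polynomials on $\R^N$ of degree
at most $D$. Define
\[
\cC_\Omega(\vec f)(x)=\sup_{P\in\cP_n}\ \sup_{0<r_1<r_2<\infty}
\Big|\int_{r_1<|y|<r_2}e^{iP(y)}\frac{\Omega(y/|y|)}{|y|^n}
\prod_{j=1}^mf_j(x-y_j)\,dy\Big| .
\]
The phase may contain linear terms, as well as terms that couple different $y_j$.

\begin{theorem}\label{thm:main}
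Let $1<q\le\infty$ and $(p_1,\dots,p_m,p)\in\mathcal H^q$. For every
$\Omega\in L^q(\Sp^{n-1})$ with mean zero,
\[
\|\cC_\Omega(\vec f)\|_{L^p(\R^d)}\le C\,\|\Omega\|_{L^q(\Sp^{n-1})}
\prod_{j=1}^m\|f_j\|_{L^{p_j}(\R^d)},
\]
where $C$ depends only on $d,m,D,q$ and the exponents.
\end{theorem}

\begin{remark}
Among exponents with $1<p_j<\infty$ the range cannot be enlarged, since outside
$\mathcal H^q$ the estimate fails already for $P=0$ \cite[Proposition 3]{DS}. It
contains all exponents with $p>1$, and for $q=\infty$ all exponents with
$1<p_j<\infty$. The choice $P=0$ gives the theorems of \cite{DS} and \cite{Park},
which our proof does not use.
\end{remark}

One consequence is a multilinear Ricci--Stein theorem for rough kernels.

\begin{corollary}\label{cor:main}
Under the hypotheses of Theorem \ref{thm:main}, let $f_j\in L^{p_j}(\R^d)$. For
almost every $x$, the integral in the definition of $\cC_\Omega$ converges as
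$r_1\to0$ and $r_2\to\infty$, simultaneously for all $P\in\cP_n$. In particular,
\[
\vec f\longmapsto p.v.\int_{\R^n}e^{iP(x,y)}\frac{\Omega(y/|y|)}{|y|^n}
\prod_{j=1}^mf_j(x-y_j)\,dy
\]
is bounded from $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$, uniformly over all
phases that are measurable in $x$ and belong to $\cP_n$ as functions of $y$.
\end{corollary}

The proof begins with a double dyadic decomposition in the manner of \cite{DR}.
Fix a nonnegative $\beta\in C_c^\infty((\frac14,1))$ with
$\sum_{s\in\Z}\beta(2^{-s}t)=1$ for $t>0$. For $\omega\in L^1(\Sp^{n-1})$ and
$\bx=(x,\dots,x)\in\R^n$ put
\[
K_s(y)=\frac{\omega(y/|y|)}{|y|^n}\beta(2^{-s}|y|),\qquad
T_s^P(\vec f)(x)=\int_{\R^n}K_s(\bx-y)e^{iP(y)}\prod_{j=1}^mf_j(y_j)\,dy .
\]
Let $\sigma$ be the normalized surface measure. Fix a smooth $\varphi\ge0$ that
equals $1$ near $0$ and vanishes on $[1,\infty)$. Put $\phi_{0,\theta}=1$ and, for
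$k\ge1$, $\phi_{k,\theta}(\theta')=c_k\varphi(2^k|\theta-\theta'|)$, where $c_k$
makes the integral equal to $1$. Set
\begin{equation}\label{eq:pieces}
a_{k,\theta}=\phi_{k,\theta}-\phi_{k-1,\theta},\qquad
\Omega^{(k)}=\int\Omega(\theta)\,a_{k,\theta}\,d\sigma(\theta),\qquad k\ge1 .
\end{equation}
If $\Omega$ has mean zero, then $\Omega=\sum_k\Omega^{(k)}$ in $L^1$. We say that
$\omega$ is of \emph{type I} if $\omega=\Omega^{(k)}$ for some $\Omega$ with
$\|\Omega\|_\infty\le1$, and of \emph{type II} if $\omega=a_{k,\theta}$. A dyadic
cube $Q\subset\R^d$ has side length $2^{s(Q)}$.

Our first ingredient is a smoothing estimate that survives the supremum over
phases and scales.

\begin{theorem}\label{thm:smoothing}
There are $c,C>0$ such that, for $\omega$ of type I, $|f_j|\le1$ and every dyadic
cube $Q$,
\[
\int_Q\ \sup_{s\le s(Q)}\ \sup_{P\in\cP_n}|T_s^P(\vec f)(x)|\,dx\le C2^{-ck}|Q| .
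\]
\end{theorem}

The homogeneity of the kernel shows that only a few phases can contribute. Near
each of them we expand the modulation in a local Fourier series and use the decay
of $\widehat{K_0}$. Local Fourier series, together with an interpolation between
square summability and uniform decay of the coefficients of the kernel, were used
for the unmodulated bilinear operator by Bhojak and Shrivastava \cite{BS}. Fourier
expansions of the phase are used in \cite{CJ}. The proof is in Section
\ref{sec:smoothing}.

The second ingredient is linear. Let $Q_0$ be a dyadic cube and $A\ge2$. Let
$\kappa_s$, $s\le s(Q_0)$, be measurable functions on $Q_0\times\R^d$, all but
finitely many of them zero, such that
\begin{equation}\label{eq:kappa}
|\kappa_s(x,y)|\le2^{-sd}\one_{|x-y|\le2^s},\qquad
|\kappa_s(x,y)-\kappa_s(x,y')|\le A2^{-s(d+1)}|y-y'| .
\end{equation}
No regularity in $x$ is assumed. For $\vartheta\in\cP_d$ and dyadic
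$Q\subset Q_0$ put
\begin{gather*}
U_s^\vartheta f(x)=\int\kappa_s(x,y)e^{i\vartheta(y)}f(y)\,dy,\\
N_Qf(x)=\sup_{x\in I\subset Q}\ \sup_{x'\in I}\ \sup_{s(I)\le a\le b\le s(Q)}
\Big|\sum_{s=a}^bU_s^0f(x')\Big| ,
\end{gather*}
where $I$ runs over dyadic cubes.

\begin{theorem}\label{thm:linear}
Let $B\ge\log_2A$, and suppose that
\begin{equation}\label{eq:test}
|\{x\in Q:N_Qf(x)>B\}|\le2^{-d-4}|Q|
\end{equation}
for all dyadic $Q\subset Q_0$ and all $|f|\le1$. Let $x\mapsto\Theta_x\in\cP_d$ be
measurable with finite range, and put $Uf(x)=\sum_sU_s^{\Theta_x}f(x)$. There is a
set $E$ with $|E|\le|Q_0|/A$ such that the following hold, with $C$ depending only
on $d$, $D$ and $r$.

\textup{(a)} For $r>1$,
\[
\frac1{|Q_0|}\int_{Q_0\setminus E}|Uf|\le CB^2\Big(\frac1{|Q_0|}\int_{3Q_0}|f|^r\Big)^{1/r}.
\]

\textup{(b)} For every integer $\nu_0\ge0$ there is a family $\mathcal V$ of pairs
$(I,\vartheta)$, with $I\subset Q_0$ dyadic, $\vartheta\in\cP_d$ and
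$\sum_{\mathcal V}|I|\le2^{\nu_0+1}|Q_0|$, such that for $|f|\le1$
\[
|Uf(x)|\le\sup_{\substack{(I,\vartheta)\in\mathcal V\\x\in I}}\ \sup_{b\le s(I)}
\Big|\sum_{s\le b}U_s^\vartheta f(x)\Big|
+C(\nu_0+B)\sup_s|U_s^{\Theta_x}f(x)|+\mathcal E(x),
\]
where $\mathcal E\ge0$ and $\int_{Q_0\setminus E}\mathcal E\le CB^22^{-\nu_0/4}|Q_0|$.
\end{theorem}

Kernels that are regular in one variable, with a nontangential hypothesis, were
introduced in \cite{BDJST}. Logarithmic dependence on the Lipschitz constant is in
the spirit of \cite{Bec}. The proof follows the scheme of densities, trees and
forests from \cite{Fef,Lie,ZK,BDJST}. We give it in full in Section
\ref{sec:linear}, because part (b) is not contained in those statements. It is this
part that carries decay from the unmodulated operator over to the Carleson
operator.

In Section \ref{sec:main} we apply Theorem \ref{thm:linear} to each $f_j$ in turn,
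absorbing the other functions and their phases into $\kappa_s$. Part (a) gives
bounds that grow slowly in $k$, and part (b) with Theorem \ref{thm:smoothing} gives
a bound that decays. We then interpolate and split $\Omega$ according to its size,
as in \cite{GHHP,DS,Park}.

\section{Notation and toolbox}

We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ if
$X\le C_\epsilon2^{\epsilon k}Y$ for every $\epsilon>0$. The letter $c$ denotes a
positive constant that may change from line to line. The dyadic cube of side $2^s$
containing $x$ is $I_s(x)$, and $\langle f\rangle_I$ is the average of $|f|$ over
$I$. We write $M$ for the uncentered maximal operator over cubes,
$M_rf=(M|f|^r)^{1/r}$, and $dy_{\hat\jmath}=\prod_{i\ne j}dy_i$. Put
\[
\cM_\omega(\vec f)=\sup_s\sup_{P\in\cP_n}|T_s^P(\vec f)|,\qquad
\cC^\flat_\omega(\vec f)=\sup_{P\in\cP_n}\sup_{a\le b}\Big|\sum_{s=a}^bT_s^P(\vec f)\Big| .
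\]
A superscript $t$ on a maximal operator restricts it to scales $s\le t$.

Until the end of the proof all input functions are bounded. By continuity in $P$
and monotone convergence, we may restrict the suprema to a fixed finite range of
scales and to finitely many polynomials, provided that the estimates are uniform.
The suprema are then attained by measurable selections. We call this
\emph{linearizing}.

For a polynomial $P$, let $\|P\|$ be the sum of the moduli of its nonconstant
coefficients, and let $\|P\|_I=\sup_IP-\inf_IP$. By equivalence of norms, for cubes
$I\subset I'$ whose side lengths have ratio $2^l$,
\begin{equation}\label{eq:growth}
\|P\|_I\le\|P\|_{I'},\qquad\|P\|_I\lesssim2^{-l}\|P\|_{I'},\qquad
\|P\|_{3I}\lesssim\|P\|_I .
\end{equation}
A polynomial in $\cP_n$ is \emph{split} if it has the form $\sum_jP_j(y_j)$. We
write $P_\mix$ for the sum of the monomials of $P$ that involve at least two of the
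blocks $y_j$.

\begin{lemma}[{\cite[Propositions 2.1 and 2.2]{SW}}]\label{lem:vdc}
Fix a ball $B_0$ and a bound for the degree. There is $c_0>0$ such that, for real
polynomials $P$, Lipschitz functions $\chi$ supported in $B_0$, and $\mu>0$,
\begin{gather}
\Big|\int e^{iP}\chi\Big|\lesssim(1+\|P\|)^{-c_0}(\|\chi\|_\infty+\|\nabla\chi\|_\infty),
\label{eq:vdc}\\
|\{y\in B_0:|P(y)|\le\mu\}|\lesssim\Big(\frac{\mu}{|P(0)|+\|P\|}\Big)^{c_0}.
\label{eq:sub}
\end{gather}
\end{lemma}

The next lemma is a form of Lerner's local mean oscillation inequality \cite{Ler}.
Put $\gamma_0=2^{-d-3}$.

\begin{lemma}\label{lem:lerner}
Let $g$ and $h\ge0$ be real measurable functions on a dyadic cube $Q_0$. Suppose
that there are numbers $c_Q$, with $c_{Q_0}=0$, such that
$|\{x\in Q:|g(x)-c_Q|>h(x)\}|\le\gamma_0|Q|$ for all dyadic $Q\subset Q_0$. Then
$\|g\|_{L^p(Q_0)}\lesssim\|h\|_{L^p(Q_0)}$ for $0<p<\infty$.
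\end{lemma}

\begin{proof}
Let $h_Q=(h\one_Q)^*(\gamma_0|Q|)$, where $*$ is the decreasing rearrangement. Then
$((g-c_Q)\one_Q)^*(2^{-d-2}|Q|)\le h_Q$, and every median of $g$ on $Q_0$ has
modulus at most $h_{Q_0}$. By Lerner's formula in the form of
\cite[Theorem 2.3]{Hyt},
\[
|g|\le h_{Q_0}+2\sum_{Q\in\mathcal S}h_Q\one_Q\quad\text{a.e.},
\]
where the cubes of $\mathcal S$ have pairwise disjoint subsets of at least half
their measure. The $L^p$ norm of the right side is $\lesssim\|\sup_Qh_Q\one_Q\|_p$.
For $p\le1$ this follows by subadditivity, and for $p>1$ by duality and the maximal
theorem. Finally, the weak $(1,1)$ inequality gives
$|\{\sup_Qh_Q\one_Q>\lambda\}|\le\gamma_0^{-1}|\{h>\lambda\}|$.
\end{proof}

For $\alpha\in(0,1)^m$ write $|\alpha|=\sum_j\alpha_j$. We use the multilinear
Marcinkiewicz theorem in the following form.

\begin{theorem}[{\cite[Theorem 7.2.2 and Corollary 7.2.4]{Gra}}]\label{thm:interp}
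Suppose that an $m$-linear operator $T$ satisfies
$\|T(\one_{F_1},\dots,\one_{F_m})\|_{1/|\alpha|}\le C_\alpha\prod_j|F_j|^{\alpha_j}$
for all sets $F_j$ of finite measure and all $\alpha$ in an open subset of
$(0,1)^m$. Then $\|T(\vec f)\|_{1/|\alpha|}\lesssim\prod_j\|f_j\|_{1/\alpha_j}$ for
these $\alpha$ and all simple functions $f_j$. The constant depends on $T$ only
through the $C_\alpha$.
\end{theorem}

\section{Estimates for a single scale}

For $\omega$ of either type, it is immediate from \eqref{eq:pieces} that
\begin{equation}\label{eq:size}
\int K_0=0,\qquad\|K_0\|_1+2^{-k}\|\nabla K_0\|_1\lesssim1,\qquad
\|K_0\|_\infty+\|\nabla K_0\|_\infty\lesssim2^{kn}.
\end{equation}
For type I we also have $|K_0|+2^{-k}|\nabla K_0|\lesssim1$, and therefore
$\cM_\omega(\vec f)\lesssim\prod_jMf_j$. For type II there is a substitute in each
variable.

\begin{proposition}\label{prop:tube}
Let $\omega=a_{k,\theta}$ and $1\le j\le m$. There is a linear map $\Gamma_j$ of
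$\R^d$, with $\|\Gamma_j\|\lesssim1$ and $|\det\Gamma_j|\gtrsim2^{-kd}$, such that
\[
\int\big(|K_0(y)|+2^{-k}|\nabla K_0(y)|\big)\,dy_{\hat\jmath}
\lesssim|\det\Gamma_j|^{-1}\one_{|\Gamma_j^{-1}y_j|\le1}.
\]
\end{proposition}

\begin{proof}
The integrand is $\lesssim2^{kn}\int_0^1\one_{|y-t\theta|\le C2^{-k}}\,dt$. Put
$\ell=|\theta_j|+2^{-k}$. The integral in $y_{\hat\jmath}$ is then at most a
constant times
\[
2^{kd}\,|\{t\in[0,1]:|y_j-t\theta_j|\le C2^{-k}\}|\lesssim2^{k(d-1)}/\ell .
\]
Let $\Gamma_j$ dilate by $C'\ell$ along a line containing $\theta_j$ and by
$C'2^{-k}$ on its orthogonal complement, with $C'$ large.
\end{proof}

The next estimate uses the norm of $\widehat{K_0}$ in $L^{2m/(m-1)}$. For $m=2$,
compare the $L^q$ criterion of \cite{GHS} and the counting lemma of \cite{BS}.

\begin{proposition}\label{prop:single}
Put $\delta=2^{-k/(2m)}$ for type I and $\delta=1$ for type II. For distinct
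$i,i'\in\{0,\dots,m\}$,
\[
\Big|\int f_0\,T_s^0(\vec f)\Big|\lesssim\delta\,\|f_i\|_2\|f_{i'}\|_2
\prod_{j\in\{0,\dots,m\}\setminus\{i,i'\}}\|f_j\|_\infty .
\]
\end{proposition}

\begin{proof}
By scaling, let $s=0$. For type II use H\"older's inequality and \eqref{eq:size}.
For type I, write $\widehat{K_0}(\xi)=C\int\omega G_\xi\,d\sigma$, where
$G_\xi(\theta)=\int\beta(r)e^{-2\pi ir\theta\cdot\xi}\,dr/r$. This function has
Lipschitz constant $O(|\xi|)$ and is $O((1+|\theta\cdot\xi|)^{-2})$. Hence
\[
|\widehat{K_0}(\xi)|\lesssim\min\{2^{-k}|\xi|,|\xi|^{-1}\}\le2^{-k/2}.
\]
Since $\|\widehat{K_0}\|_2\lesssim1$, we get
$\|\widehat{K_0}\|_{2m/(m-1)}\lesssim\delta$. With $\rho=2m/(m+1)$, H\"older's and
Young's inequalities give
\[
\Big|\int f_0\,T_0^0(\vec f)\Big|\le\|\widehat{K_0}\|_{\rho'}
\big(|\widehat{f_0}|^\rho*\dots*|\widehat{f_m}|^\rho(0)\big)^{1/\rho}
\lesssim\delta\prod_{j=0}^m\|f_j\|_2 .
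\]
Apply this to $f_0\one_I$ and $f_j\one_{3I}$, and sum over the unit dyadic cubes $I$
by the Cauchy--Schwarz inequality.
\end{proof}

The remaining two estimates require no regularity of $\omega$.

\begin{proposition}\label{prop:mixed}
If $|\omega|\le1$, $|f_j|\le1$ and $P\in\cP_n$, then
\[
\Big|\int K_0(y)e^{iP(y)}\prod_jf_j(y_j)\,dy\Big|\lesssim(1+\|P_\mix\|)^{-c}.
\]
\end{proposition}

\begin{proof}
Let $\lambda=\|P_\mix\|\ge1$. First replace $K_0$ by a function $\chi$ supported in
the unit ball, with $\chi$ and $\nabla\chi$ bounded. For some $j$, writing $u=y_j$
and $v$ for the other variables, some nonconstant monomial in $v$ has in $P$ a
coefficient $\pi(u)$ with $\|\pi\|\gtrsim\lambda$. By the Cauchy--Schwarz
inequality in $v$, the square of the integral is
\[
\lesssim\iint\Big|\int e^{i(P(u,v)-P(u',v))}\chi(u,v)\overline{\chi(u',v)}\,dv\Big|\,du\,du'.
\]
By \eqref{eq:sub}, $|\pi(u)-\pi(u')|\ge\lambda^{1/2}$ outside a set of measure
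$O(\lambda^{-c})$. So \eqref{eq:vdc} proves the claim for $\chi$.

For $K_0$, put $G=e^{iP}\prod_jf_j$. Polar coordinates and the Cauchy--Schwarz
inequality on the sphere give
\[
\Big|\int K_0G\Big|^2\lesssim\int_{1/4}^4\Big|\int G(y)\overline{G(ty)}\,
\beta(|y|)\beta(t|y|)\,|y|^{-n}\,dy\Big|\,\frac{dt}t .
\]
The mixed part of $P(y)-P(ty)$ has norm at least $|1-t|\lambda$. Apply the first
case and integrate in $t$.
\end{proof}

Estimates of the following kind were proved by Chen and Ji \cite{CJ}, using
coordinates that go back to Christ and Rubio de Francia \cite{CR}. We include a
proof of the version that we need.

\begin{proposition}\label{prop:two}
If $|\omega|\le1$, $0<|h|\lesssim1$ and $P\in\cP_n$, then
\[
\Big|\int K_0(y)\overline{K_0(y+h)}e^{iP(y)}\,dy\Big|\lesssim|h|^{-C}(1+\|P\|)^{-c}.
\]
\end{proposition}

\begin{proof}
Let $\lambda=\|P\|\ge1$ and $\eta=|h|$. After a rotation, $h=(\eta,0,\dots,0)$.
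Write $y=(t,\rho e)$ with $t\in\R$, $\rho>0$ and $e\in\Sp^{n-2}$, and put
$P_e(t,\rho)=P(t,\rho e)$. The coefficients of $P_e$ are homogeneous polynomials in
$e$. By \eqref{eq:sub}, $\|P_e\|\gtrsim\lambda^{1/2}$ outside a set of $e$ of
measure $O(\lambda^{-c})$, which is empty if $n=2$. We discard this set. We also
discard the region $\rho<\varepsilon$, at a cost of $O(\varepsilon)$, where
$\varepsilon\in(0,1)$ is chosen below.

For fixed $e$, put $u=t/\rho$ and $v=(t+\eta)/\rho$. Then $v>u$,
$|u|,|v|\le1/\varepsilon$ and $dt\,d\rho=\rho^3\eta^{-1}du\,dv$. The first angular
factor depends only on $u$ and the second only on $v$. So the integral over the
half-plane is
\[
\mathcal I_e=\iint b_1(u)b_2(v)e^{i\Phi(u,v)}\chi(u,v)\,du\,dv,\qquad
\Phi(u,v)=P_e\Big(\frac{\eta u}{v-u},\frac\eta{v-u}\Big),
\]
with $|b_1|,|b_2|\le1$. The real amplitude $\chi$ and its total variation in $u$ are
$O(1/\eta)$, since for fixed $v$ the point $y$ moves monotonically along a ray. With
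$\Psi=\Phi(u,v)-\Phi(u,v')$, the Cauchy--Schwarz inequality gives
\[
|\mathcal I_e|^2\lesssim\varepsilon^{-1}\iint\Big|\int e^{i\Psi}\chi(u,v)\chi(u,v')\,du\Big|\,dv\,dv'.
\]

The function $\pi=(v-u)^{D+1}(v'-u)^{D+1}\partial_u\Psi$ is a polynomial in
$(u,v,v')$ that depends linearly on $P_e(\eta\,\cdot)$. Suppose that $\pi=0$. Then
$\partial_u\Phi$ is independent of $v$, and letting $v\to\infty$ shows that
$\partial_u\Phi=0$. Letting $u\to-\infty$ then shows that $\Phi$, and hence $P_e$,
is constant. By equivalence of norms, therefore,
\[
\mu:=|\pi(0)|+\|\pi\|\gtrsim\eta^D\|P_e\|\gtrsim\eta^D\lambda^{1/2}.
\]
By \eqref{eq:sub} and rescaling, the part of $[-1/\varepsilon,1/\varepsilon]^3$
where $|\pi|\le\mu^{1/2}$ has measure $O(\varepsilon^{-3}\mu^{-c})$. For fixed
$v,v'$, the rest of the domain consists of $O(1)$ intervals on which the rational
function $\partial_u\Psi$ is monotone and
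$|\partial_u\Psi|\gtrsim\varepsilon^{2D+2}\mu^{1/2}$. An integration by parts
yields $|\mathcal I_e|\lesssim(\eta\varepsilon)^{-C}\lambda^{-c}$. Take
$\varepsilon$ to be a small negative power of $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:smoothing}}\label{sec:smoothing}

\subsection{One scale}
We first show that, for every dyadic cube $I$,
\begin{equation}\label{eq:onescale}
\int_I\sup_P|T_{s(I)}^P(\vec f)|\lesssim2^{-ck}|I| .
\end{equation}
We may take $I=[0,1)^d$, so that only $y\in[-1,2]^n$ matters. Linearize with phases
$P_x$, and let $R\ge1$.

Bounded translations change $\|P\|$ and $\|P_\mix\|$ by bounded factors. By
Proposition \ref{prop:mixed}, the points $x$ with $\|(P_x)_\mix\|>R$ contribute
$O(R^{-c})$, and we remove them. Next, as long as some remaining point $x_l$ has
the property that the set $X_l$ of remaining $z$ with $\|P_z-P_{x_l}\|\le R$ has
measure at least $1/R$, we remove $X_l$. This stops after at most $R$ steps and
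leaves a set $X_0$.

\subsection*{Estimate on $X_0$}
By duality and the Cauchy--Schwarz inequality in $y$, the square of
$\int_{X_0}|T_0^{P_x}(\vec f)(x)|\,dx$ is
\[
\lesssim\int_{X_0}\int_{X_0}\Big|\int K_0(\bx-y)\overline{K_0(\mathbf z-y)}
e^{i(P_x-P_z)(y)}\,dy\Big|\,dx\,dz .
\]
The pairs with $\|P_x-P_z\|\le R$ have measure at most $1/R$. For the others,
Proposition \ref{prop:two} bounds the inner integral by a constant times
$\min\{1,|x-z|^{-C}R^{-c}\}$. So $X_0$ contributes $O(R^{-c})$.

\subsection*{Estimate on $X_l$}
Here $P_x=P^l+P_x'$, where $P^l$ is split and independent of $x$, and
$\|P_x'\|\le2R$. Multiply $e^{iP_x'}$ by a fixed cutoff and expand it in a Fourier
series. On $[-1,2]^n$ this gives
\[
e^{iP_x'(y)}=\sum_{\xi\in\Z^n}b_\xi(x)e^{2\pi i\xi\cdot y/10},\qquad
|b_\xi(x)|\lesssim R^{n+1}(1+|\xi|)^{-n-1}.
\]
For each $\xi$, the factor $e^{iP^l(y)}e^{2\pi i\xi\cdot y/10}$ can be absorbed into
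the functions $f_j$. By Proposition \ref{prop:single}, $X_l$ contributes
$O(R^{n+1}2^{-k/(2m)})$.

The total is $O(R^{-c}+R^{n+2}2^{-k/(2m)})$. Taking $R$ to be a small power of
$2^k$ proves \eqref{eq:onescale}.

\subsection{All scales}
Let $\cM_j=\cM_\omega^{s(Q)}(f_1,\dots,f_j,1,\dots,1)$. We prove
$\int_Q\cM_j\lesssim2^{-ck}|Q|$ by induction on $j$. The function $\cM_0$ is the
constant $\sup_P|\int K_0e^{iP}|$, so the case $j=0$ follows from
\eqref{eq:onescale}.

Let $j\ge1$, and put $f_i=1$ for $i>j$. Linearize $\cM_j$ with scales $s_x$ and
phases $P_x$. This gives $|Wf_j|$, where $W$ has the kernel
\[
\kappa(x,y_j)=\int K_{s_x}(\bx-y)e^{iP_x(y)}\prod_{i\ne j}f_i(y_i)\,dy_{\hat\jmath},
\qquad|\kappa(x,y_j)|\lesssim2^{-s_xd}\one_{|x-y_j|\le2^{s_x}} .
\]
Split $Q$ into $2k$ sets according to the residue of $s_x$ modulo $2k$. By duality,
it suffices to prove $\|W^*g\|_2^2\lesssim2^{-ck}|Q|$ for every $|g|\le1$ supported
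in one of them. We expand the square as an integral over pairs $(x,z)$.

\subsection*{Estimate for equal scales}
Let $g_I$ be the restriction of $g$ to $\{x\in I:s_x=s(I)\}$. Then $W^*g_I$ is
supported in $3I$ and is $O(\langle g_I\rangle_I)$. Applying \eqref{eq:onescale}
with $W^*g_I$ in place of $f_j$, we get
\[
\|W^*g_I\|_2^2=\langle WW^*g_I,g_I\rangle\lesssim2^{-ck}\|g_I\|_1 .
\]
The cubes $3I$ of a given scale have bounded overlap, and
$\sum_I\|g_I\|_1\le|Q|$. So the pairs with $s_x=s_z$ contribute $O(2^{-ck}|Q|)$.

\subsection*{Estimate for different scales}
Suppose that $s_z\le s_x-2k$. We claim that
\[
\Big|\int\kappa(x,y_j)\overline{\kappa(z,y_j)}\,dy_j\Big|
\lesssim2^{-s_xd}\one_{|x-z|\le2^{s_x+1}}\big(\cM_{j-1}(z)+2^{-k}\big).
\]
Indeed, insert the definition of $\kappa(x,y_j)$ and replace $y_j$ by $z$ in the
argument of $K_{s_x}$. Since $|\nabla K_0|\lesssim2^k$, the error is accounted for
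by the term $2^{-k}$. For fixed $y_i$, $i\ne j$, the phase $P_x$ is a polynomial in
$y_j$, so
$|\int e^{iP_x(y)}\overline{\kappa(z,y_j)}\,dy_j|\le\cM_{j-1}(z)$. This proves the
claim.

These pairs therefore contribute at most a constant times
\[
\int_QM(\one_Q\cM_{j-1})+2^{-k}|Q|\lesssim|Q|^{1/2}\|\cM_{j-1}\|_{L^2(Q)}+2^{-k}|Q| .
\]
Since $\cM_{j-1}\lesssim1$, the induction hypothesis bounds this by
$C2^{-ck}|Q|$. \qed

\section{Proof of Theorem \ref{thm:linear}}\label{sec:linear}

We may assume that $Q_0=[0,1)^d$ and that $f$ is supported in $3Q_0$. All cubes
$I,Q$ in this section are dyadic subcubes of $Q_0$. Let $s_*$ be the lowest scale
with $\kappa_s\ne0$.

\subsection{The unmodulated operator}

\begin{lemma}\label{lem:N}
For $1<p<\infty$ we have $\|N_Qf\|_{L^p(Q)}\lesssim B\|f\|_{L^p(3Q)}$.
\end{lemma}

\begin{proof}
We may assume that $f$ is supported in $3Q$. We first show that
\begin{equation}\label{eq:weakN}
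|\{x\in Q:N_Qf(x)>CB\langle f\rangle_{3Q}\}|\le\gamma_0|Q| .
\end{equation}
Let $\langle f\rangle_{3Q}=1$. Take a Calder\'on--Zygmund decomposition
$f=g+\sum_Wb_W$ at a constant height so large that
$|\bigcup5W|\le2^{-d-5}|Q|$. The function $g$ is handled by \eqref{eq:test}.

If $x\notin5W$, then only scales $s\ge s(W)$ with
$\operatorname{dist}(x,W)\lesssim2^s$ contribute to $N_Qb_W(x)$. By
\eqref{eq:kappa} and the cancellation of $b_W$, each contributes
$O(2^{-sd}\min\{1,A2^{s(W)-s}\}\|b_W\|_1)$. Hence
\[
\int_{Q\setminus5W}N_Qb_W\lesssim\|b_W\|_1\log_2A ,
\]
and Chebyshev's inequality gives \eqref{eq:weakN}.

For $Q'\subsetneq Q$, let $c_{Q'}$ be the supremum defining $N_Qf$, taken only over
cubes $I\supset Q'$. Then $c_{Q'}\le N_Qf\le c_{Q'}+N_{Q'}f$ on $Q'$. By
\eqref{eq:weakN}, Lemma \ref{lem:lerner} applies with $h=CB\,Mf$.
\end{proof}

\subsection{Decomposition by density}
Put $Y(I,\vartheta)=\{x\in I:\|\Theta_x-\vartheta\|_I\le1\}$. For each $\nu\ge0$ we
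select a family $\cU_\nu$ of pairs $u=(I_u,\vartheta_u)$. Go through the cubes $I$
in order of decreasing size. Select $(I,\vartheta)$ whenever
$|Y(I,\vartheta)|\ge2^{-\nu}|I|$ and $Y(I,\vartheta)$ is disjoint from the sets
$Y_u=Y(I_u,\vartheta_u)$ already selected, and pass to the next cube when no such
$\vartheta$ is left. Then $\sum_{\cU_\nu}|I_u|\le2^\nu$, and
\begin{equation}\label{eq:cover}
|Y(I,\vartheta)|\ge2^{-\nu}|I|\ \Longrightarrow\
I\subset I_u\text{ and }\|\vartheta-\vartheta_u\|_I\le2\text{ for some }u\in\cU_\nu .
\end{equation}
Define
\[
V_\nu(x,s)=\{u\in\cU_\nu:I_s(x)\subset I_u,\ \|\Theta_x-\vartheta_u\|_{I_s(x)}\le3\}.
\]
This set shrinks as $s$ increases. Let $\tau_\nu(x)$ be the largest $s$ for which it
is nonempty, or $-\infty$ if there is none. Since $\Theta$ has finite range,
\eqref{eq:cover} shows that, for almost every $x$, we have $\tau_\nu(x)=0$ for all
large $\nu$.

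Let $L_\nu=C_0(\nu+\lceil\log_2A\rceil)$, where $C_0$ is a large integer depending
on $d$ and $D$. Put
$t_\nu=\max_{\nu'\le\nu}(\tau_{\nu'}+L_{\nu'})$ and $t_{-1}=-\infty$. We say that a
scale $s\in[s_*,0]$ has \emph{level $\nu$ at $x$} if
\[
t_{\nu-1}(x)<s\le\tau_\nu(x)+L_\nu .
\]
For almost every $x$, each scale has exactly one level. Thus
$U=\sum_\nu U^{[\nu]}$, where $U^{[\nu]}f(x)$ is the sum of $U_s^{\Theta_x}f(x)$
over the scales of level $\nu$ at $x$.

\begin{lemma}\label{lem:dens}
Let $\nu\ge1$ and $\vartheta\in\cP_d$. Let $Z$ be the set of $z\in Q$ for which
there is a scale $s$ with $\tau_{\nu-1}(z)<s\le s(Q)$ and
$\|\Theta_z-\vartheta\|_{I_s(z)}\le1$. Then $|Z|\lesssim2^{-\nu}|Q|$.
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that the admissible $s$ are bounded below.
Let $\mathcal I$ be the collection of the cubes $I_s(z)$ that occur. If $I$ contains
such a cube $I_s(z)$, then $|Y(I,\vartheta)|<2^{1-\nu}|I|$. Otherwise
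\eqref{eq:cover} would give an element of $V_{\nu-1}(z,s)$, contrary to
$s>\tau_{\nu-1}(z)$.

For $z\in Z$, let $I(z)$ be the smallest cube that contains $z$ and a member of
$\mathcal I$. Then $I(z)\subset I_s(z)$, so $z\in Y(I(z),\vartheta)$. The child of
$I(z)$ containing $z$ is a maximal cube containing no member of $\mathcal I$.
Distinct such children are disjoint subsets of $Q$. Summing over them gives
$|Z|\le2^{1-\nu}2^d|Q|$.
\end{proof}

\subsection{Trees}
Let $u\in\cU_\nu$ and $G\subset I_u$. For $x\in G$, let $[a(x),b(x)]$ be a
measurably chosen interval of scales of level $\nu$ at $x$, with
$u\in V_\nu(x,b(x))$. We call
\[
U_uf(x)=\one_G(x)\sum_{s=a(x)}^{b(x)}U_s^{\Theta_x}f(x)
\]
a \emph{tree} with top $u$.

\begin{lemma}\label{lem:tree}
For $\rho>1$,
\[
\|U_uf\|_2\lesssim B2^{-\nu/2}\|f\|_2,\qquad
\|U_uf\|_1\lesssim B\int_{Y_u}M_\rho f .
\]
\end{lemma}

\begin{proof}
For $s\le b(x)$, \eqref{eq:growth} gives
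\begin{equation}\label{eq:taylor}
\big|U_s^{\Theta_x}f(x)-e^{i(\Theta_x-\vartheta_u)(x)}U_s^{\vartheta_u}f(x)\big|
\lesssim2^{s-b(x)}\langle f\rangle_{3I_s(x)} .
\end{equation}
Hence $|U_uf(x)|\le C\inf_{I_{a(x)}(x)}\Phi$, where
$\Phi=N_{I_u}(e^{i\vartheta_u}f)+M(f\one_{3I_u})$. We claim that
\[
|\{|U_uf|>C\lambda\}|\lesssim2^{-\nu}|\{x\in I_u:\Phi(x)>\lambda\}| .
\]
For $x$ in the set on the left, $\Phi>\lambda$ on $I_{a(x)}(x)$. This settles the
case $\nu=0$. For $\nu\ge1$, take $s=a(x)-L_{\nu-1}$. Then $s>\tau_{\nu-1}(x)$, and
$\|\Theta_x-\vartheta_u\|_{I_s(x)}\le1$ by \eqref{eq:growth}. Apply Lemma
\ref{lem:dens} to each maximal cube among the $I_{a(x)}(x)$ to obtain the claim.

Both estimates now follow from Lemma \ref{lem:N}. For the second, use also
H\"older's inequality and $2^{-\nu}|I_u|\le|Y_u|$.
\end{proof}

The scales of level $\nu$ above $\tau_\nu(x)$ contribute $O(L_\nu Mf(x))$. The
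remaining ones form trees, after we choose a top in $V_\nu(x,\tau_\nu(x))$ for each
$x$. Since the sets $Y_u$ are disjoint and
$\int_{Q_0}M_\rho f\lesssim\|f\|_\rho$, we obtain
\begin{equation}\label{eq:Lrho}
\|U^{[\nu]}f\|_1\lesssim(\nu+1)B\,\|f\|_\rho,\qquad\rho>1 .
\end{equation}

\subsection{Decay in the level}
Fix $\nu$ and write $L=L_\nu$ and $V=V_\nu$. Let $E_\nu$ consist of the points that
lie in $I_u$ for more than $2^L$ pairs $u\in\cU_\nu$, together with the points of
each $I_u$ within distance $2^{s(I_u)-L/2}$ of its boundary. Then
$|E_\nu|\lesssim2^{\nu-L/2}$. So $E=\bigcup_\nu E_\nu$ has measure at most $1/A$ if
$C_0$ is large. We shall prove that
\begin{equation}\label{eq:L2}
\int_{Q_0\setminus E_\nu}|U^{[\nu]}f|\lesssim(\nu+1)^2B^22^{-\nu/2}\|f\|_2 .
\end{equation}
For $\nu=0$ this follows from \eqref{eq:Lrho}, so let $\nu\ge1$.

For $x\notin E_\nu$ and $0\le j\le L$, let $\Sigma_j(x)$ be the set of scales $s$ of
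level $\nu$ at $x$ such that
\[
\#V(x,s+L)\ge2^j\quad\text{and}\quad\#V(x,s-L)<2^{j+1}.
\]
These sets are disjoint intervals. Any other scale of level $\nu$ either lies in
$(\tau_\nu(x)-L,\tau_\nu(x)+L]$, or satisfies
$\#V(x,s+L)<2^{j+1}\le\#V(x,s-L)$ for some $j\le L$. So there are $O(L^2)$ other
scales.

\subsection*{Estimate for the other scales}
Let $Wf(x)=U_{s_x}^{\Theta_x}f(x)$ on a measurable set on which $s_x$ has level
$\nu$ at $x$, and let $Wf=0$ elsewhere. By \eqref{eq:vdc}, for $|g|\le1$,
\[
\|W^*g\|_2^2\lesssim\iint_{s_z\le s_x,\ |x-z|\le2^{s_x+1}}2^{-s_xd}
\min\big\{1,A\|\Theta_x-\Theta_z\|_{I_{s_z}(z)}^{-c_0}\big\}\,dz\,dx .
\]
Fix $x$. If $\|\Theta_x-\Theta_z\|_{I_{s_z}(z)}\le c2^{L_{\nu-1}}$ with $c$ small,
then $\|\Theta_x-\Theta_z\|_{I_s(z)}\le1$ for
$s=s_z-L_{\nu-1}>\tau_{\nu-1}(z)$. By Lemma \ref{lem:dens}, applied to $O(1)$ cubes
of scale $s_x$, these $z$ have measure $O(2^{-\nu}2^{s_xd})$. For all other $z$, the
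minimum is $\lesssim A2^{-c_0L_{\nu-1}}\le2^{-\nu}$.

Hence $\|Wf\|_1\lesssim2^{-\nu/2}\|f\|_2$, and the other scales contribute
$O(L^22^{-\nu/2}\|f\|_2)$ to \eqref{eq:L2}.

\subsection*{Estimate for the scales in $\Sigma_j$}
Fix $j$, and write $\Sigma_j(x)=[a(x),b(x)]$ when this set is nonempty. We separate
the trees by a random selection, similar to the isolation argument of \cite{VV}.
Mark each $u\in\cU_\nu$ independently with probability $2^{-j-1}$. Let $G_u$ be the
set of $x\notin E_\nu$ with $\Sigma_j(x)\ne\emptyset$ such that
\[
u\in V(x,b(x)+L),\quad\text{and $u$ is the only marked element of }V(x,a(x)-L).
\]
The sets $G_u$ are disjoint. Each $x\notin E_\nu$ with $\Sigma_j(x)\ne\emptyset$
belongs to one of them with probability at least
\[
2^j\,2^{-j-1}(1-2^{-j-1})^{2^{j+1}}\ge\tfrac18 .
\]
Let $U_u$ be the tree with top $u$, set $G_u$ and scales $\Sigma_j(x)$. For some
marking, the scales in $\Sigma_j$ contribute at most $8\|\sum_uU_uf\|_1$ to
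\eqref{eq:L2}. Since there are $L+1$ values of $j$, it suffices to prove
\begin{equation}\label{eq:forest}
\Big\|\sum_uU_u^*g\Big\|_2^2\lesssim B^22^{-\nu}\qquad\text{for }|g|\le1 .
\end{equation}
By Lemma \ref{lem:tree}, the diagonal terms sum to
$O(B^22^{-\nu}\sum_u|G_u|)$, which is acceptable.

Let $U_{v,\ge t}$ and $U_{v,<t}$ be the parts of $U_v$ with scales at least $t$ and
below $t$. Ordering the two scales, we bound the off-diagonal terms by the sum, over
$\iota=0,1$, of
\begin{equation}\label{eq:off}
\sum_v\sum_{u\ne v}\int_{G_u}\sum_{s\in\Sigma_j(x)}
\Big|\int\kappa_s(x,y)e^{i(\Theta_x-\vartheta_v)(y)}H_{v,s}(y)\,dy\Big|\,dx ,
\end{equation}
where $H_{v,s}=e^{i\vartheta_v}U_{v,\ge s+\iota}^*g$.

Suppose that the inner integral is nonzero. Then there are $z\in G_v$ and a scale
$t$ with $s\le t\le s(I_v)-L$ and $|x-z|\le2^{t+1}$. Since $z\notin E_\nu$, it
follows that $x\in I_v$, and so $I_s(x)\subset I_v$. As $v$ is marked and $v\ne u$,
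we have $v\notin V(x,a(x)-L)$. Therefore
$\|\Theta_x-\vartheta_v\|_{I_{a(x)-L}(x)}>3$, and \eqref{eq:growth} gives
\begin{equation}\label{eq:sep}
\|\Theta_x-\vartheta_v\|_{I_s(x)}\gtrsim2^{L+s-a(x)}.
\end{equation}

Next we estimate the amplitude. We have
$\|\Theta_z-\vartheta_v\|_{I_t(z)}\le3$ for $z\in G_v$ and $t\in\Sigma_j(z)$. So
\eqref{eq:kappa} gives
\[
|\nabla H_{v,s}|\lesssim\sum_{t\ge s}A2^{-t}\lesssim A2^{-s}.
\]
On $I=I_s(x)$ we have
$|H_{v,s}|\le|U_v^*g|+|U^*_{v,<s+\iota}(g\one_{3I})|$. The last function is the
adjoint of a tree applied to $g\one_{3I}$, so its average over $I$ is $O(B)$ by
Lemma \ref{lem:tree}. Hence
\[
\sup_{3I}|H_{v,s}|\lesssim M(U_v^*g)(x)+B+A .
\]
Now apply \eqref{eq:vdc} with \eqref{eq:sep}, and sum the geometric series in $s$.
The sets $G_u$ are disjoint and $\|U_v^*g\|_2\lesssim B|I_v|^{1/2}$, so
\eqref{eq:off} is
\[
\lesssim A2^{-c_0L}\sum_v\int_{I_v}\big(M(U_v^*g)+B+A\big)
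\lesssim A(A+B)2^{\nu-c_0L}\lesssim B2^{-\nu}
\]
if $C_0$ is large. This proves \eqref{eq:forest}, and with it \eqref{eq:L2}.

\subsection{Conclusion}
For (a), let $\|f\|_r=1$ and $1<\rho<r$. For each $\nu$, apply \eqref{eq:L2} to
$f\one_{|f|\le2^{\nu/4}}$, whose $L^2$ norm is $O(2^{\nu/4})$. Apply
\eqref{eq:Lrho} to the remaining part, whose $L^\rho$ norm is $O(2^{-c\nu})$. The
resulting series in $\nu$ is $O(B^2)$.

For (b), take $\mathcal V=\bigcup_{\nu\le\nu_0}\cU_\nu$. By \eqref{eq:L2}, the
levels $\nu>\nu_0$ may be included in $\mathcal E$. The other levels consist of all
scales $s\le t_{\nu_0}(x)$. If there are any, choose $\nu\le\nu_0$ with
$t_{\nu_0}(x)=\tau_\nu(x)+L_\nu$, and choose $u\in V_\nu(x,\tau_\nu(x))$. For
$s\le\tau_\nu(x)-L_{\nu_0}$, replace $\Theta_x$ by $\vartheta_u$ as in
\eqref{eq:taylor}. The total error is $O(2^{-L_{\nu_0}})$, which we also include in
$\mathcal E$. At most $2L_{\nu_0}\lesssim\nu_0+B$ scales remain, and they give the
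middle term. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For $\omega$ of type I or II, write $\cM=\cM_\omega$. For
$J\subset\{1,\dots,m\}$, let $S_J$ be defined like $\cC_\omega^\flat$, but with the
supremum restricted to phases $\sum_{j\in J}P_j(y_j)$. Put $S=S_{\{1,\dots,m\}}$.

We use four lemmas. The first removes the mixed terms of the phase, the next two
give slow growth in $k$, and the last gives decay. The sets $F_j$ have finite
measure.

\begin{lemma}\label{lem:split}
Let $\omega$ be of either type, $|f_j|\le\one_{F_j}$ and $r>1$. Then
\[
\cC^\flat_\omega(\vec f)\lesssim S(\vec f)+k\cM(\vec f)+2^{-k}\prod_j(M\one_{F_j})^{1/r}.
\]
\end{lemma}

\begin{lemma}\label{lem:growthI}
Let $\omega$ be of type I, $1<p_j<\infty$ and $\frac1p=\sum_j\frac1{p_j}$. Then
$\|S(\vec f)\|_p\lessapprox\prod_j\|f_j\|_{p_j}$.
\end{lemma}

\begin{lemma}\label{lem:growthII}
Let $\omega$ be of type II, $1<p<\infty$ and $1\le j\le m$. Then, uniformly in
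$\theta$, $\|S(\vec f)\|_p\lessapprox\|f_j\|_p\prod_{i\ne j}\|f_i\|_\infty$.
\end{lemma}

\begin{lemma}\label{lem:decay}
Let $\omega$ be of type I and $|f_j|\le\one_{F_j}$. Then
$\|S(\vec f)\|_4\lesssim2^{-ck}\min_j|F_j|^{1/4}$.
\end{lemma}

\subsection{Deduction of the theorem}
For $\alpha\in(0,1)^m$, let $\mathcal N_\omega(\alpha)$ be the best constant in
\[
\|\cC^\flat_\omega(\vec f)\|_{1/|\alpha|}\le\mathcal N_\omega(\alpha)\prod_j|F_j|^{\alpha_j},
\qquad|f_j|\le\one_{F_j}.
\]
By H\"older's inequality, $\mathcal N_\omega$ is log-convex. The term $\cM$ in Lemma
\ref{lem:split} is bounded by $C\prod_jMf_j$ for type I. It is bounded by the
function $CM^{\Gamma_j}f_j$ of Section \ref{sec:pfII} for type II, and its decay is
given by \eqref{eq:M4} below.

For type I, the lemmas thus give $\mathcal N_\omega(\alpha)\lessapprox1$ for all
$\alpha$, and $\mathcal N_\omega(\frac1{4m},\dots,\frac1{4m})\lesssim2^{-ck}$. By
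log-convexity,
\begin{equation}\label{eq:NI}
\mathcal N_{\Omega^{(k)}}(\alpha)\lesssim2^{-c(\alpha)k}\|\Omega\|_\infty,
\qquad\alpha\in(0,1)^m,
\end{equation}
with $c(\alpha)>0$. For type II and $|\alpha|<1$, they give
$\|\cC^\flat_\omega(\vec f)\|_{1/|\alpha|}\lessapprox\min_j|F_j|^{|\alpha|}$, which
is at most $\prod_j|F_j|^{\alpha_j}$. By \eqref{eq:pieces} and Minkowski's
inequality,
\begin{equation}\label{eq:NII}
\mathcal N_{\Omega^{(k)}}(\alpha)\lessapprox\|\Omega\|_1,\qquad|\alpha|<1 .
\end{equation}
Neither estimate requires $\Omega$ to have mean zero.

We may assume that $q<\infty$, since every point of $\mathcal H^\infty$ lies in
$\mathcal H^q$ for large finite $q$. Let $\|\Omega\|_q=1$ and $\alpha_j=1/p_j$. The
hypothesis says that $\sum_j(\alpha_j-1/q')_+<1/q$. Choose $0<t<1/q'$ with
$\sum_j(\alpha_j-t)_+<1-t$, and take $\alpha_j'$ slightly smaller than
$\min\{1,\alpha_j/t\}$. Then
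\[
\alpha=t\alpha'+(1-t)\alpha'',\qquad\alpha',\alpha''\in(0,1)^m,\quad|\alpha''|<1 .
\]
Splitting by the size of $|\Omega|$, write $\Omega=\sum_{l\ge0}\Omega_l$ with
$\|\Omega_l\|_\infty\le2^l$ and $\|\Omega_l\|_1\lesssim2^{-l(q-1)}$. By
\eqref{eq:NI}, \eqref{eq:NII} and log-convexity,
\[
\mathcal N_{\Omega_l^{(k)}}(\alpha)\lesssim2^{-ck}2^{lt-l(1-t)(q-1)}
=2^{-ck}2^{-lq(1/q'-t)}.
\]
For a finite range of scales,
$\cC^\flat_\Omega\le\sum_{k,l}\cC^\flat_{\Omega_l^{(k)}}$. Summing the
$\min\{1,p\}$-th powers of the norms gives $\mathcal N_\Omega(\alpha)\lesssim1$.
The set of admissible $\alpha$ is open. So Theorem \ref{thm:interp}, applied after
linearizing, gives the asserted bound for $\cC^\flat_\Omega$.

It remains to pass to sharp truncations. A sharp truncation differs from a sum of
consecutive $T_s^P$ only at $O(1)$ scales. Hence
$\cC_\Omega(\vec f)\le\cC^\flat_\Omega(\vec f)+C\cM_{|\Omega|}(|f_1|,\dots,|f_m|)$.
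Moreover,
\[
\cM_{|\Omega|}(\vec f)\le\cC^\flat_{|\Omega|-\|\Omega\|_1}(\vec f)
+C\|\Omega\|_1\prod_jMf_j ,
\]
and $|\Omega|-\|\Omega\|_1$ has mean zero. This proves the theorem for simple
functions. For general $f_j\in L^{p_j}$, the bound for $\cM_{|\Omega|}$ and monotone
convergence show that, for almost every $x$, all truncated integrals converge
absolutely. The theorem follows by dominated convergence and Fatou's lemma. \qed

\subsection{Proof of Lemma \ref{lem:split}}
Fix $x$ and $P$. Let $P'$ be the mixed part of $y\mapsto P(\bx-y)$, and put
$\mu_s=\|P'(2^s\cdot)\|$ and $\Pi=\prod_jM\one_{F_j}(x)\le1$. Note that
$\mu_{s+1}\ge2\mu_s$.

If $\mu_s\le2^{-Ck}$, removing $P'$ from the phase changes $T_s^P(\vec f)(x)$ by
$O(2^{kn}\mu_s\Pi)$. These scales form a half-line, and after the change their sum
is bounded by $S(\vec f)(x)$. If $\mu_s\ge2^{Ck}$, then \eqref{eq:size} and
Proposition \ref{prop:mixed} give
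\[
|T_s^P(\vec f)(x)|\lesssim2^{kn}\min\{\mu_s^{-c},\Pi\}\le2^{kn}\mu_s^{-c/r'}\Pi^{1/r}.
\]
For $C$ large, both geometric series are $O(2^{-k}\Pi^{1/r})$. Only $O(k)$ scales
remain, and each is bounded by $\cM(\vec f)(x)$. \qed

\subsection{Preparations for the other three lemmas}
Let $\Gamma$ be the identity, or one of the maps $\Gamma_j$ of Proposition
\ref{prop:tube}. Put $\Lambda=(n+1)k$. By \eqref{eq:size}, if
$|x-x'|\lesssim2^t$, then
\begin{equation}\label{eq:reg}
\sum_{s>t+\Lambda}\sup_P|T_s^P(\vec f)(x)-T_s^P(\vec f)(x')|
\lesssim2^{-k}\prod_jMf_j(x).
\end{equation}

\begin{lemma}\label{lem:global}
Let $h\ge0$, and suppose that
$|\{x\in\Gamma Q:S_J^{s(Q)}(\vec f)(x)>h(x)\}|\le\gamma_0|\Gamma Q|$ for all dyadic
$Q$. Then, for $0<p<\infty$ and every dyadic $Q_0$,
\[
\|S_J^{s(Q_0)}(\vec f)\|_{L^p(\Gamma Q_0)}\lesssim
\Big\|h+k\cM(\vec f)+2^{-k}\prod_jMf_j\Big\|_{L^p(\Gamma Q_0)}.
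\]
The same estimate holds for $S_J$ on $\R^d$.
\end{lemma}

\begin{proof}
For $Q\subset Q_0$, let $c_Q$ be the value at the center of $\Gamma Q$ of
$S_J(\vec f)$, with scales restricted to $s(Q)+\Lambda<s\le s(Q_0)$. Thus
$c_{Q_0}=0$. By \eqref{eq:reg}, on $\Gamma Q$ we have
\[
|S_J^{s(Q_0)}(\vec f)-c_Q|\le S_J^{s(Q)}(\vec f)+\Lambda\cM(\vec f)+C2^{-k}\prod_jMf_j .
\]
Apply Lemma \ref{lem:lerner} after the change of variables $\Gamma$. For the last
assertion, sum over all $Q_0$ of the largest scale in use.
\end{proof}

The following estimate for the unmodulated operator starts the inductions.

\begin{lemma}\label{lem:base}
Put $\delta_1=2^{-ck}$ for type I, with $c$ small, and $\delta_1=1$ for type II.
For $|f_j|\le1$, dyadic $Q$ and $\lambda>0$,
\[
|\{x\in Q:S_\emptyset^{s(Q)}(\vec f)(x)>\lambda\}|\lesssim k\delta_1|Q|/\lambda .
\]
\end{lemma}

\begin{proof}
Write $T^{\le t}=\sum_{s\le t}T_s^0(\vec f)$. We first show that
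\begin{equation}\label{eq:LP}
\int_Q|T^{\le s(Q)}|\lesssim k\delta|Q| ,
\end{equation}
with $\delta$ as in Proposition \ref{prop:single}. We may assume that the $f_j$ are
supported in $3Q$. Let $|f_0|\le\one_Q$.

Apply a Littlewood--Paley decomposition to $f_0,\dots,f_m$ in
$\int f_0T_s^0(\vec f)$, and group the terms by their largest frequency $2^{-l}$.
By translation invariance, the $m+1$ frequencies sum to zero. So for each $l$ we get
$O(1)$ terms with the following properties. All entries are $O(1)$ and have
spectrum in $\{|\xi|\lesssim2^{-l}\}$. Two entries, $g_l$ and $g_l'$, are
projections of two of the functions to annuli $|\xi|\approx2^{-l}$. Each such term
is
\[
\lesssim\min\{\delta,\,2^{s-l},\,2^{k+l-s}\}\,\|g_l\|_2\|g_l'\|_2 .
\]
The first bound is Proposition \ref{prop:single}. The second follows from
$\int K_s=0$ and Bernstein's inequality. For the third, one of the two annular
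entries has index at least $1$. Write it as a divergence, integrate by parts, and
use $\|\nabla K_s\|_1\lesssim2^{k-s}$. The sum of the minimum over $s$ is
$O(k\delta)$, and $\sum_l\|g_l\|_2\|g_l'\|_2\lesssim|Q|$. This proves
\eqref{eq:LP}.

Now let $x\in Q$, $a\le s(Q)$ and $I=I_{a-\Lambda}(x)$. By \eqref{eq:reg}, the value
of $T^{\le s(Q)}-T^{\le a}$ at $x$ differs from its average over $I$ by
$O(2^{-k})$. On $I$ we have $|T^{\le a}|\le|T^{\le s(I)}|+\Lambda\cM^{s(Q)}(\vec f)$.
Using \eqref{eq:LP} for $I$, we obtain on $Q$
\[
S_\emptyset^{s(Q)}(\vec f)\lesssim M(\one_QT^{\le s(Q)})
+kM(\one_Q\cM^{s(Q)}(\vec f))+k\delta+2^{-k}.
\]
Conclude by the weak $(1,1)$ inequality, \eqref{eq:LP} and Theorem
\ref{thm:smoothing}. For type II, use $\cM(\vec f)\lesssim1$ in place of that
theorem.
\end{proof}

\subsection*{The kernel for the induction step}
Let $j\notin J$, and linearize $S_{J\cup\{j\}}^{s(Q_0)}(\vec f)$ on $\Gamma Q_0$.
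This gives scales $a(x)\le b(x)$ and a phase $P_x(y)+\Theta_x(y_j)$, where $P_x$ is
split and involves only the blocks in $J$. For a weight $w$ and a small constant
$c_1$, put
\begin{equation}\label{eq:kernel}
\kappa_s(x,y_j)=c_1w(x)\one_{[a(x),b(x)]}(s)\int K_s(\bx-y)e^{iP_x(y)}
\prod_{i\ne j}f_i(y_i)\,dy_{\hat\jmath}.
\end{equation}
Then $|Uf_j|$ is $c_1w$ times the linearized operator.

To check \eqref{eq:test}, let $I\subset Q$, $x,x'\in\Gamma I$ and
$s(I)\le a\le b\le s(Q)$. We estimate the scales up to $s(I)+\Lambda$ by their size
and apply \eqref{eq:reg} to the others. This gives
\begin{equation}\label{eq:nt}
\Big|\sum_{s=a}^bU_s^0f_j(x')\Big|\lesssim w(x')\big(S_J^{s(Q)}(\vec f)(x)+k\Pi(x)\big).
\end{equation}
Here $\Pi=\prod_i\|f_i\|_\infty$ in general. For type I, with $\Gamma$ the identity,
we may take $\Pi=\prod_iMf_i$. In checking \eqref{eq:test}, the test function takes
the place of $f_j$, while the kernel stays fixed.

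\subsection{Proof of Lemma \ref{lem:growthI}}
Fix $r>1$. We prove the following statement by induction on $\#J$. For all
$\epsilon,\gamma>0$ there is $C$ such that, for every dyadic $Q$,
\begin{equation}\label{eq:indI}
\Big|\Big\{x\in Q:S_J^{s(Q)}(\vec f)(x)>C2^{\epsilon k}\prod_{i\in J}M_rf_i(x)\Big\}\Big|
\le\gamma|Q|
\end{equation}
whenever $|f_i|\le1$ for $i\notin J$. The case $J=\emptyset$ is Lemma
\ref{lem:base}.

To add $j$ to $J$, assume that no $f_i$ vanishes almost everywhere, and use
\eqref{eq:kernel} with $w=\prod_{i\in J}(M_rf_i)^{-1}$. Then \eqref{eq:kappa} holds
with any $A\ge2^k$, and we take $A=2^{k+1}/\gamma$, where $\gamma<1$.

On $Q$ we have $M_rf_i\lesssim M_r(f_i\one_{3Q})+\inf_QM_rf_i$. By the weak type
inequality, $M_rf_i\lesssim\inf_QM_rf_i$ outside any prescribed small fraction of
$Q$. Thus, outside such a fraction,
\[
w(x')\prod_{i\in J}M_rf_i(x)\lesssim1\qquad\text{for all }x'\in Q .
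\]
Together with \eqref{eq:nt} and \eqref{eq:indI}, this gives \eqref{eq:test} with
$B\lessapprox1$. By Theorem \ref{thm:linear}(a) and Chebyshev's inequality,
$|Uf_j|\lessapprox M_rf_j$ outside a subset of $Q_0$ of measure $\gamma|Q_0|$. This
is \eqref{eq:indI} for $J\cup\{j\}$.

Finally, take $1<r<\min_jp_j$. Apply Lemma \ref{lem:global} with
$h=C2^{\epsilon k}\prod_jM_rf_j$, and use H\"older's inequality. \qed

\subsection{Proof of Lemma \ref{lem:growthII}}\label{sec:pfII}
We prove by induction on $\#J$ that
\begin{equation}\label{eq:indII}
\|S_J^{s(Q)}(\vec f)\|_{L^p(Q)}\lessapprox|Q|^{1/p}
\end{equation}
for all $1<p<\infty$, all dyadic $Q$ and all $|f_i|\le1$. For $J=\emptyset$, use
Lemma \ref{lem:base}, and then Lemma \ref{lem:global} with $h=Ck$.

Let $j\notin J$, $\Gamma=\Gamma_j$ and $|f_i|\le1$ for $i\ne j$. Write
$M_r^\Gamma f=(M_r(f\circ\Gamma))\circ\Gamma^{-1}$ and $M^\Gamma=M_1^\Gamma$.
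Proposition \ref{prop:tube} gives $\cM(\vec f)\lesssim M^\Gamma f_j$. It also shows
that, for $w=1$, the kernels $|\det\Gamma|\,\kappa_s(\Gamma x,\Gamma y)$ satisfy
\eqref{eq:kappa} with $A=2^{k+1}/\gamma_0$.

The set $\Gamma Q$ is covered by $O(1)$ dyadic cubes of scale $s(Q)$, and
$|\Gamma Q|\gtrsim2^{-kd}|Q|$. Given small $\epsilon>0$, apply \eqref{eq:indII} with
$p=2d/\epsilon$ and loss $2^{\epsilon k/2}$. For $|f_j|\le1$ and $C$ large,
Chebyshev's inequality gives
\[
|\{x\in\Gamma Q:S_J^{s(Q)}(\vec f)(x)>C2^{\epsilon k}\}|\le2^{-d-4}|\Gamma Q| .
\]
By \eqref{eq:nt}, the transformed kernels satisfy \eqref{eq:test} with
$B\lessapprox1$.

Theorem \ref{thm:linear}(a) now verifies the hypothesis of Lemma \ref{lem:global}
for $J\cup\{j\}$, with $h=C2^{\epsilon k}M_r^\Gamma f_j$ and any $r>1$. The
$L^p$ norm of $M_r^\Gamma$ does not depend on $\Gamma$. Hence
\[
\|S_{J\cup\{j\}}(\vec f)\|_p\lessapprox\|f_j\|_p,\qquad1<p<\infty .
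\]
Replacing $f_j$ by $f_j\one_{3Q}$ gives \eqref{eq:indII} for $J\cup\{j\}$. Taking
$J$ to be the complement of $\{j\}$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:decay}}
We prove by induction on $\#J$ that there is $c_J>0$ with
\begin{equation}\label{eq:indIII}
|\{x\in Q:S_J^{s(Q)}(\vec f)(x)>C2^{-c_Jk}\}|\lesssim2^{-c_Jk}|Q|
\end{equation}
for all dyadic $Q$ and all $|f_i|\le1$. The case $J=\emptyset$ is Lemma
\ref{lem:base}.

To add $j$, use \eqref{eq:kernel} with $w=1$ and $A=2^k$. By \eqref{eq:nt} and
\eqref{eq:indI}, condition \eqref{eq:test} holds with $B\lessapprox1$. Apply Theorem
\ref{thm:linear}(b) with $\nu_0=\lfloor c_Jk/2\rfloor$, and consider its three
terms.

For $(I,\vartheta)\in\mathcal V$, the first term is bounded on $I$ by $S_J^{s(I)}$,
with $f_j$ replaced by $e^{i\vartheta}f_j$. By \eqref{eq:indIII}, it is
$O(2^{-c_Jk})$ outside a set of measure
\[
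\lesssim2^{-c_Jk}\sum_{\mathcal V}|I|\lesssim2^{-c_Jk/2}|Q_0| .
\]
The second term is $\lessapprox\cM^{s(Q_0)}(\vec f)$, so its integral over $Q_0$ is
$O(2^{-ck}|Q_0|)$ by Theorem \ref{thm:smoothing}. The integral of the third term over
$Q_0\setminus E$ is $\lessapprox2^{-c_Jk/8}|Q_0|$. Since $|E|\le2^{-k}|Q_0|$,
Chebyshev's inequality gives \eqref{eq:indIII} for $J\cup\{j\}$.

Now let $|f_j|\le\one_{F_j}$, and assume that $|F_1|$ is the smallest of the
$|F_j|$. We have $|T_s^P(\vec f)(x)|\le C\langle\one_{F_1}\rangle_{3I_s(x)}$. For
$\lambda>0$, let $W$ run over the maximal dyadic cubes with
$C\langle\one_{F_1}\rangle_{3W}>\lambda$. Then $\sum|W|\lesssim|F_1|/\lambda$, and
Theorem \ref{thm:smoothing} gives
\[
|\{\cM(\vec f)>\lambda\}|\le\sum_W|\{x\in W:\cM^{s(W)}(\vec f)(x)>\lambda\}|
\lesssim2^{-ck}\lambda^{-2}|F_1| .
\]
Since $\cM(\vec f)\lesssim1$, it follows that
\begin{equation}\label{eq:M4}
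\|\cM(\vec f)\|_4\lesssim2^{-ck}\min_j|F_j|^{1/4}.
\end{equation}

By \eqref{eq:indI} with $r=3/2$ and by \eqref{eq:indIII}, the hypothesis of Lemma
\ref{lem:global} holds for $S$ with
\[
h=C\min\{2^{-ck},2^{\epsilon k}M_{3/2}f_1\}\lesssim2^{-(c-\epsilon)k/2}(M\one_{F_1})^{1/3}.
\]
For bounded $k$, only \eqref{eq:indI} is needed here. Choose $\epsilon<c$. Since
$\|(M\one_{F_1})^{1/3}\|_4\lesssim|F_1|^{1/4}$, Lemma \ref{lem:global} and
\eqref{eq:M4} complete the proof. \qed

\section{Proof of Corollary \ref{cor:main}}

Let $\mathcal O(\vec f)(x)$ be the supremum over $P\in\cP_n$ of the limiting
oscillation of the truncated integrals as $r_1\to0$ and $r_2\to\infty$. If
$g_j\in C_c^\infty(\R^d)$, then $\mathcal O(\vec g)=0$ everywhere, because $\Omega$
has mean zero and $e^{iP(y)}\prod_jg_j(x-y_j)$ is smooth and compactly supported in
$y$. By multilinearity,
\[
\mathcal O(\vec f)\le2\sum_{j=1}^m\cC_\Omega(g_1,\dots,g_{j-1},f_j-g_j,f_{j+1},\dots,f_m).
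\]
Let $g_j\to f_j$ in $L^{p_j}$. Theorem \ref{thm:main} shows that
$\mathcal O(\vec f)=0$ almost everywhere. The operator in the second assertion is
therefore defined almost everywhere, and it is dominated pointwise by
$\cC_\Omega(\vec f)$. \qed

\end{document}
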